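\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Deformation to different complete intersections]{Deformation of a finite map to complete intersections of different multidegrees}
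\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 2$ and every characteristic $p>0$ we construct smooth projective varieties which are limits of complete intersections of arbitrarily many different multidegrees. They are coverings built from the Frobenius map and the Koszul complex.

We deduce an algebraic counterpart of Sullivan's classification. After adding a common set of degrees, two polarized complete intersections are deformation equivalent over $\ZZ$ if and only if they have the same degree and Chern classes. For almost all multidegrees with entries at most $D$, where $D\geq (n+1)^4$ is fixed, nothing needs to be added.

We give applications to moduli spaces and to good reduction over number fields.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Sernesi \cite{Se}, complete intersections of dimension $n\geq2$ and of a given multidegree form an open set in their moduli space, K3 surfaces excepted. The closure of this set is much harder to understand. Mori \cite{Mo} found smooth limits which are weighted complete intersections. Catanese and Lee \cite{CL} proved that a canonically polarized limit of complex hypersurfaces is an iterated univariate covering, whenever the embeddings converge to a generically finite morphism. Ottem and Schreieder \cite{OS} treated specializations of quintics and of septic threefolds, also in positive and mixed characteristic. In higher codimension there are few results; see \cite{EH}, \cite{KPR} for curves in $\PP^3$, and \cite[Theorem 6.15]{DLT} for an example in $\PP^4$.

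The first question about these closures is whether they can meet: \emph{is the multidegree invariant under deformation in the large?}

The question is prompted by topology. Libgober and Wood \cite{LW1}, \cite{LW2} discovered diffeomorphic complete intersections with different multidegrees. Sullivan conjectured that for $n\geq3$ the diffeomorphism type depends only on the degree, the Pontryagin classes and the Euler number. This was proved by Kreck and Traving for sufficiently divisible degrees \cite{Kr} and by Crowley and Nagy for $n=4$ \cite{CN}, and a proof in general is given in the recent preprint \cite{Sul}. Different multidegrees are sometimes said to lie in different connected components of the moduli space (see the account of \cite[Corollary 8.3]{LW2} in \cite{CN}). Openness alone, however, only separates irreducible components.

We show that in positive and mixed characteristic the closures do meet, in every dimension. They meet so often that the moduli space over $\ZZ$ remembers, stably, nothing of the multidegree except the degree and the Chern classes. We know of no earlier deformation equivalence between different multidegrees in dimension $n\geq 3$, in any characteristic.

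Two deformations enter the construction. The first is the one of \cite{Mo} and \cite[Example 1.1]{CL}. If $\sigma$ and $f$ are forms of degrees $a$ and $pa$, then the equations
\[
\sigma=ty,\qquad y^p=f
\]
define a hypersurface of degree $pa$ for $t\neq0$, and a covering of the hypersurface $\{\sigma=0\}$ for $t=0$. Deformations of this kind preserve the Hilbert function, so they can never change the multidegree.

The second takes several variables $y_0,\dots,y_n$ of the same weight and imposes
\[
x_0y_0+\dots+x_ny_n=tz,
\]
where the $x_j$ are linear forms with no common zero on the base. For $t=0$ the sum of line bundles in which the covering lives degenerates to a bundle which is not split. In characteristic $p$ the relation is inherited by the $p$-th powers, and for this reason the covering survives the degeneration. Doing this along the whole Koszul complex of $x_0,\dots,x_n$, we get a single covering which can be unfolded in two ways, along the even or along the odd terms of the complex.

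\begin{example} {\bf (Two threefolds with a common limit).}\label{three}
Let exponents denote repetitions. The threefolds of multidegrees
\[
(2^5,4^4,6^6,10)\ \text{ in }\PP^{19}\qquad\text{and}\qquad(3^6,4^4,5,8^4)\ \text{ in }\PP^{18}
\]
have the same degree and Chern classes, and canonical bundle $\hol(52)$. There is a smooth projective threefold in characteristic $2$ which is a limit of both families. It is also the reduction of a member of each family defined over a number field.
\end{example}

The use of the Frobenius map of a vector bundle as a substitute for the power map of a line bundle goes back to Quillen's work on the Adams conjecture \cite{Qu}. Power maps of line bundles are at the basis of the topological treatment of complete intersections in \cite{CN}. Frobenius was used to degenerate split bundles, in a different way, in \cite{KPR}.

The first part of the main theorem constructs the common limits, inside an arbitrary projective manifold. The second part is the classification. We prove both in Section 3 and give applications in Section 4.

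Our families pass through positive characteristic in an essential way. We do not decide whether the multidegree is invariant under deformations over $\CC$ for $n\geq3$, nor Mori's question on hypersurfaces of prime degree.

Throughout, $n\geq2$ is fixed, and varieties are defined over algebraically closed fields unless otherwise stated.

\section{Statement of the main theorem}

We begin with some terminology.

\begin{definition}\label{multi}
i) A {\bf multidegree} $\bd=(d_1,\dots,d_c)$ is an unordered list of positive integers. We write it additively, $\bd=[d_1]+\dots+[d_c]$, and call $|\bd|=c$ its length. For complete intersections in projective space the entries $1$ are irrelevant, and we then set $[1]=0$.

ii) We put
\[
\deg\bd=\prod_i d_i,\qquad s_k(\bd)=\sum_i(d_i^k-1).
\]
Two multidegrees are {\bf numerically equivalent} if $\deg,s_1,\dots,s_n$ take the same values on them.

iii) A multidegree is {\bf $D$-abundant} if its entries are at most $D$, and each of $2,3,\dots,D$ occurs at least $2^{n+3}\sqrt D$ times.

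iv) For a prime $p$, an integer $a\geq1$ and $\epsilon\in\{0,1\}$ we define
\[
\bu^\epsilon(p,a)=\sum_{i\equiv\epsilon}\binom{n+1}{i}[p(a+i)]+\sum_{i\not\equiv\epsilon}\binom{n+1}{i}[a+i],
\]
where $0\leq i\leq n+1$ and the congruences are modulo $2$.
\end{definition}

We denote by $X(\bd)$ a smooth $n$-dimensional complete intersection of multidegree $\bd$ in projective space, polarized by $H=\hol(1)$. Then
\begin{equation}\label{chern}
H^n=\deg\bd,\qquad \ch_k(T_{X(\bd)})=\bigl(n+1-s_k(\bd)\bigr)\frac{H^k}{k!}\quad(k\geq1).
\end{equation}
So numerical equivalence means that the degrees agree, and that the Chern classes are the same multiples of the powers of $H$.

\begin{definition}
i) {\bf Deformation equivalence over $\ZZ$} is the equivalence relation on smooth polarized varieties generated by the following one: to be geometric fibres of a smooth projective family, with a relatively ample line bundle, over a connected scheme of finite type over $\ZZ$.

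ii) Let $Z\subset\PP^N$ be a smooth variety and $\phi_0:W_0\to Z$ a finite morphism. A {\bf 1-parameter deformation of $\phi_0$ to multidegree $\bd$} consists of a smooth projective family $\sW\to T$ over a smooth connected pointed curve $(T,0)$, with special fibre $W_0$, and of a finite $T$-morphism $\Phi:\sW\to Z\times T$ extending $\phi_0$. We require that, for $t\neq0$, $\Phi_t$ embeds $W_t$ as a complete intersection of multidegree $\bd$ in $Z$.
\end{definition}

The equations of smooth complete intersections of multidegree $\bd$ form an open subscheme $U_\bd$ of an affine space over $\ZZ$. By Bertini's theorem it has points in every characteristic. Hence all the varieties $X(\bd)$, over all fields, are deformation equivalent over $\ZZ$.

In characteristic $p$ we write $E^{(p)}$ for the pull back of a vector bundle $E$ by the absolute Frobenius. Its transition matrices are obtained from those of $E$ by raising each entry to the $p$-th power. Raising the fibre coordinates to the $p$-th power therefore defines a map of total spaces $\Tot(E)\to\Tot(E^{(p)})$, $y\mapsto y^{(p)}$. For a bundle map $\delta$ we have $(\delta y)^{(p)}=\delta^{(p)}y^{(p)}$.

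\begin{definition}
A {\bf Frobenius covering} of $B$ is a subscheme of $\Tot(E)$ given by an equation
\[
y^{(p)}=f+Ay,\qquad f\in H^0(B,E^{(p)}),\quad A\in\Hom(E,E^{(p)}).
\]
It is finite and flat of degree $p^{\operatorname{rk}E}$ over $B$, since locally the monomials with all exponents smaller than $p$ form a basis of its algebra.
\end{definition}

\begin{theorem}\label{MT}
(A) Let $a_1,\dots,a_m$ be positive integers and let $\be$ be a multidegree. Let $Z\subset\PP^N$ be a smooth connected projective variety in characteristic $p>0$, of dimension $n+2^{n+1}m+|\be|$.

Then there are a smooth connected projective $n$-fold $W_0$ and a morphism $\phi_0:W_0\to Z$, which is a Frobenius covering of a smooth complete intersection in $Z$, with the following property. For every $(\epsilon_1,\dots,\epsilon_m)\in\{0,1\}^m$, the morphism $\phi_0$ has a 1-parameter deformation to multidegree
\[
\be+\bu^{\epsilon_1}(p,a_1)+\dots+\bu^{\epsilon_m}(p,a_m).
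\]

(B1) Let $D\geq(n+1)^4$, and let $\bd,\bd'$ be $D$-abundant. Then $X(\bd)$ and $X(\bd')$ are deformation equivalent over $\ZZ$ if and only if $\bd$ and $\bd'$ are numerically equivalent.

(B2) Two arbitrary multidegrees $\bd,\bd'$ are numerically equivalent if and only if there is a multidegree $\be$ such that $X(\bd+\be)$ and $X(\bd'+\be)$ are deformation equivalent over $\ZZ$.

(B3) Suppose that $\bd,\bd'$ are numerically equivalent, and that they become equal when each entry is replaced by its largest divisor prime to $p$. Then for a suitable $\be$ there is a finite morphism $W_0\to\PP^N$ over $\overline\FF_p$ which has 1-parameter deformations to both multidegrees $\bd+\be$ and $\bd'+\be$.
\end{theorem}

\begin{remark}
i) Example \ref{three} is the case $n=3$, $p=2$, $m=a_1=1$, $\be=0$.

ii) The chain of families in (B1) uses the spaces $U_\bd$ together with families as in (A), for primes $p\leq\sqrt D$.

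iii) In characteristic zero, fibrewise maps of degree larger than one tend to force a bundle to split; compare \cite{AK}. We know no substitute for Frobenius coverings there.
\end{remark}

\section{Auxiliary results and proof of the main theorem}

Generic smoothness is not available in characteristic $p$, and the next lemma replaces it. It is the reason for the linear term in the definition of a Frobenius covering.

\begin{lemma}\label{smooth}
Let $E_1,\dots,E_l$ be vector bundles on a smooth $n$-dimensional variety $B$ in characteristic $p$. For each $\alpha$ let
\[
S_\alpha\subset H^0(B,E_\alpha^{(p)}),\qquad H_\alpha\subset\Hom(E_\alpha,E_\alpha^{(p)})
\]
be finite dimensional subspaces. Assume that at each point of $B$ the space $S_\alpha$ surjects onto the $1$-jets of $E_\alpha^{(p)}$, and $H_\alpha$ surjects onto the fibre of $E_\alpha^\vee\otimes E_\alpha^{(p)}$. Then for general $f_\alpha\in S_\alpha$, $A_\alpha\in H_\alpha$ the equations
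\[
y_\alpha^{(p)}=f_\alpha+A_\alpha y_\alpha\qquad(1\leq\alpha\leq l)
\]
define a smooth $n$-dimensional subscheme of $\Tot(\bigoplus E_\alpha)$.
\end{lemma}

\begin{proof}
Let $r_\alpha$ be the rank of $E_\alpha$ and $r=\sum r_\alpha$. Fix a point $\xi=(b,y)$ of the total space, and trivialize the $E_\alpha$, hence the $E_\alpha^{(p)}$, near $b$. Put
\[
v_\alpha=f_\alpha(b)+A_\alpha(b)y_\alpha-y_\alpha^{(p)},
\]
and let $D_\alpha$ be the $r_\alpha\times n$ matrix of derivatives of $f_\alpha+A_\alpha y_\alpha$ along $B$ at $\xi$. The affine linear map
\[
(f_\alpha,A_\alpha)_\alpha\longmapsto(v_\alpha,A_\alpha(b),D_\alpha)_\alpha
\]
is surjective: choose first $A_\alpha$, and then $f_\alpha$.

Since $p$-th powers have zero differential, $\xi$ is a zero at which the Jacobian has rank less than $r$ exactly when all $v_\alpha$ vanish and there are row vectors $\lambda_\alpha$, not all zero, with
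\[
\lambda_\alpha A_\alpha(b)=0\ \text{ for all }\alpha,\qquad\sum_\alpha\lambda_\alpha D_\alpha=0 .
\]
Let $I=\{\alpha:\lambda_\alpha\neq0\}$ and $r_I=\sum_{\alpha\in I}r_\alpha$. For fixed $\lambda$ these are $r_I+n$ independent linear conditions. Up to a scalar, the $\lambda$ with given $I$ depend on $r_I-1$ parameters. So the $(f_\alpha,A_\alpha)_\alpha$ which are bad at $\xi$ have codimension at least $r+n+1$. As $\xi$ varies in dimension $r+n$, a general choice is bad at no point.
\end{proof}

We turn to the combinatorics behind (B1). Set
\begin{equation}\label{rho}
\rho(p,a):=\bu^0(p,a)-\bu^1(p,a)=\sum_{i=0}^{n+1}(-1)^i\binom{n+1}{i}\bigl([p(a+i)]-[a+i]\bigr).
\end{equation}
Let $J_D$ be the set of pairs $(p,a)$ with $p\leq\sqrt D$ prime, $a\geq1$ and $p(a+n+1)\leq D$.

Let $\mathcal I$ be the group of integer valued polynomials of degree at most $n$ vanishing at $0$. It has the basis $\binom{a}{1},\dots,\binom{a}{n}$. It carries the commuting endomorphisms $T_r$, $r\geq1$, given by $(T_rP)(a)=P(ra)$.

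\begin{lemma}\label{unit}
In the ring of endomorphisms of $\mathcal I$ generated by the $T_r$ there is an identity $1=\sum_q b_q(T_q-1)$, where $q$ runs over the primes $\leq n+1$.
\end{lemma}

\begin{proof}
For $1\leq k\leq n$ the integers $q^k-1$ have no common prime divisor $\ell$. Indeed, $\ell$ would differ from every $q$, so $\ell>n+1$. Then $1,2,\dots,n+1$ would be $n+1$ distinct roots of $X^k-1$ modulo $\ell$.

The matrix of $T_r$ is triangular, with diagonal $r,r^2,\dots,r^n$. Hence some integral combination $u_k$ of the $T_q-1$ has $k$-th diagonal entry $1$. Then $1-u_k$ maps the polynomials of degree $\leq k$ to those of degree $\leq k-1$, so that $(1-u_1)\cdots(1-u_n)=0$. It remains to expand this product.
\end{proof}

\begin{proposition}\label{lattice}
Let $D\geq(n+1)^4$, and let $\bd,\bd'$ be numerically equivalent multidegrees with entries at most $D$. Then, modulo $[1]$, the difference $\bd'-\bd$ is an integral combination of the $\rho(p,a)$ with $(p,a)\in J_D$.
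\end{proposition}

\begin{proof}
Let $G$ be the quotient of the free abelian group on $[1],\dots,[D]$ by $[1]$ and by these $\rho(p,a)$. Let $f(d)\in G$ be the class of $[d]$.

Call a function $\ZZ\to G$ \emph{polynomial} if it has the form $\sum_{k=0}^n\binom ak\gamma_k$ with $\gamma_k\in G$, or equivalently if its $(n+1)$-st difference vanishes. Such a function is determined by its values at $n+1$ consecutive integers. The polynomial functions vanishing at $0$ form the group $\mathcal I\otimes G$.

By \eqref{rho}, for each prime $p\leq\sqrt D$ there is a polynomial function $C_p$ such that
\[
f(pa)-f(a)=C_p(a)\qquad\text{for }1\leq a\leq D/p .
\]
Let $q\leq n+1$ be a prime. Then $q\leq\sqrt D$, and $pqa\leq D$ for $1\leq a\leq n+1$. For these $a$ we get
\[
C_p(qa)-C_p(a)=f(pqa)-f(pa)-f(qa)+f(a)=C_q(pa)-C_q(a).
\]
The two outer terms are polynomial, so they agree for all $a$. In terms of $C_p^0=C_p-C_p(0)\in\mathcal I\otimes G$ this reads
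\[
(T_q-1)C_p^0=(T_p-1)C_q^0 .
\]
Take the $b_q$ from Lemma \ref{unit} and put $P=\sum_qb_qC_q^0$. For every prime $p\leq\sqrt D$,
\[
(T_p-1)P=\sum_qb_q(T_q-1)C_p^0=C_p^0 .
\]

The function $g(d)=f(d)-P(d)+P(1)$ therefore satisfies $g(1)=0$ and
\[
g(pa)=g(a)+C_p(0)=g(a)+g(p)\qquad(p\leq\sqrt D,\ pa\leq D).
\]
Every composite $d\leq D$ has a prime factor $p\leq\sqrt D$. By induction on $d$ we find
\[
f(d)=\sum_{\ell\text{ prime}}v_\ell(d)\,g(\ell)+P(d)-P(1)\qquad(1\leq d\leq D).
\]
Sum this over the entries of $\bd$. The first term gives an element which depends only on $\deg\bd$. The rest depends only on the integers $\sum_i\bigl(\binom{d_i}k-\binom1k\bigr)$, $k\leq n$, and these are determined by $s_1(\bd),\dots,s_n(\bd)$. So $\bd$ and $\bd'$ have the same class in $G$.
\end{proof}

A relation $\rho(p,a)$ can be applied to a multidegree only if the required entries are present. Abundance guarantees this.

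\begin{lemma}\label{path}
In Proposition \ref{lattice}, assume moreover that $\bd$ and $\bd'$ are $D$-abundant. Then they are joined by a finite chain of multidegrees in which any two consecutive terms have the form $\be+\bu^\epsilon(p,a)$ and $\be+\bu^{1-\epsilon}(p,a)$, for some multidegree $\be$ and some $(p,a)\in J_D$.
\end{lemma}

\begin{proof}
For $j\in J_D$ name the two multidegrees $\bu^0(j),\bu^1(j)$ as $\bu_j^+,\bu_j^-$, in such a way that
\[
\bd'-\bd=\sum_jm_j(\bu_j^+-\bu_j^-),\qquad m_j\geq0.
\]
For a given prime $p$ and a given $x\in[2,D]$, each index $i$ allows at most one $a$ with $a+i=x$ and at most one $a$ with $p(a+i)=x$. So the multiplicity of $x$ in $\sum_j(\bu_j^++\bu_j^-)$ is at most $S:=2^{n+2}\sqrt D$.

Start from $\bd$, and replace $\bu_j^-$ by $\bu_j^+$ at each of the times $1/m_j,2/m_j,\dots,1$, breaking ties arbitrarily. Just before a replacement at time $s$, the current element is
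\[
\bw=(1-s)\bd+s\bd'+\sum_j\theta_j(\bu_j^+-\bu_j^-),\qquad|\theta_j|\leq1.
\]
By abundance each $x\in[2,D]$ has multiplicity at least $2S-S=S$ in $\bw$. Hence $\be=\bw-\bu_j^-$ is a multidegree for every $j$, as required.
\end{proof}

\noindent{\bf Proof of Theorem \ref{MT}}

We prove (A) first for $m=1$, writing $a=a_1$.

\smallskip
\emph{Step 1: the Koszul complex.} On $Z$ consider the bundles
\[
P^i=\hol_Z(a+i)^{\oplus\binom{n+1}{i}},\qquad0\leq i\leq n+1,
\]
and put $P^i=0$ for the other $i$. Choose general sections $\sigma_i$ of $P^i$, given by forms on $\PP^N$, and a general system $\tau$ of forms of multidegree $\be$. By Bertini's theorem
\[
B=\{\sigma_0=\dots=\sigma_{n+1}=\tau=0\}\subset Z
\]
is a smooth complete intersection of dimension $n$.

Choose linear forms $x_0,\dots,x_n$ without common zero on $B$, and let $Z^\circ\supset B$ be the complement in $Z$ of their common zeros. The Koszul differentials $\delta:P^i\to P^{i+1}$ of $x_0,\dots,x_n$ give a complex which is exact on $Z^\circ$. There we have subbundles
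\[
E^i=\ker(\delta|_{P^i})=\delta(P^{i-1})\subset P^i .
\]
Note that $E^0=0$ and that $E=\bigoplus E^i$ has rank $2^n$.

\smallskip
\emph{Step 2: the equations.} For $0\leq i\leq n$ choose a section $g_i$ of $(P^i)^{(p)}$ and a map $M_i:P^{i+1}\to(P^i)^{(p)}$, whose entries are general forms on $\PP^N$. The entries of $g_i$ have degree $p(a+i)\geq1$, and those of $M_i$ have degree $(p-1)(a+i)-1\geq0$. Let $y_i$ be the fibre coordinate of $P^i$, and put
\[
\varphi_i=g_i+M_iy_{i+1}\quad(0\leq i\leq n),\qquad\varphi_i=0\ \text{ otherwise}.
\]

Fix $\epsilon\in\{0,1\}$. Set $t_i=t$ for $i\equiv\epsilon$ and $t_i=0$ for $i\not\equiv\epsilon$, so that $t_it_{i+1}=0$. We define $\sW\subset\Tot(\bigoplus P^i)\times\Aff^1$ by $\tau=0$ and by the following equations, for $0\leq i\leq n+1$:
\begin{align}
\sigma_i&=t_i\,y_i,\label{e1}\\
\delta y_i&=t_i\,y_{i+1},\label{e2}\\
y_i^{(p)}&=\delta^{(p)}\varphi_{i-1}+t_i^p\,\varphi_i .\label{e3}
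\end{align}
By \eqref{e3} the $p$-th power of each fibre coordinate is an affine linear function of the fibre coordinates. Hence the projection $\Phi:\sW\to Z\times\Aff^1$ is finite, and $\sW$ is projective over $\Aff^1$.

\smallskip
\emph{Step 3: the special fibre.} For $t=0$, the equations $\tau=0$, \eqref{e1} and \eqref{e2} define $\Tot(E|_B)$. In it, $W_0$ is the Frobenius covering
\begin{equation}\label{W0}
y_i^{(p)}=\delta^{(p)}g_{i-1}+\delta^{(p)}M_{i-1}y_i,\qquad y_i\in E^i,\quad1\leq i\leq n+1 .
\end{equation}
\emph{It does not depend on $\epsilon$.}

The map $\delta^{(p)}:(P^{i-1})^{(p)}\to(E^i)^{(p)}$ is surjective, and $E^i$ is a subbundle of $P^i$. Forms of positive degree generate the $1$-jets on $B$, and forms of nonnegative degree generate the fibres. So the sections $\delta^{(p)}g_{i-1}$ and the maps $\delta^{(p)}M_{i-1}|_{E^i}$ range over spaces which satisfy the hypotheses of Lemma \ref{smooth}. Thus $W_0$ is smooth of dimension $n$.

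\smallskip
\emph{Step 4: smoothness of the family.} Since $\sW$ is proper over $\Aff^1$ and $W_0$ lies over $B$, all of $\sW$ lies over $Z^\circ$ once we restrict to a neighbourhood $T$ of $0$.

Over $Z^\circ\times T$ the equations \eqref{e2} define the total space of
\[
\sE=\bigoplus_{i\equiv\epsilon}\ker\Bigl(P^i\oplus E^{i+1}\xrightarrow{\ (\delta,\,-t)\ }E^{i+1}\Bigr).
\]
These maps are surjective, so $\sE$ is a subbundle of $\bigoplus P^i$ of rank $2^n$. Its Frobenius pull back $\sE^{(p)}$ is the subbundle of those $(\psi_i)\in\bigoplus(P^i)^{(p)}$ for which $\delta^{(p)}\psi_i=t_i^p\psi_{i+1}$.

The left hand side of \eqref{e3} lies in $\sE^{(p)}$. So does the right hand side $\psi_i=\delta^{(p)}\varphi_{i-1}+t_i^p\varphi_i$, because
\[
\delta^{(p)}\psi_i-t_i^p\psi_{i+1}
=t_i^p\delta^{(p)}\varphi_i-t_i^p\bigl(\delta^{(p)}\varphi_i+t_{i+1}^p\varphi_{i+1}\bigr)=0 .
\]
Therefore $\sW$ is the zero scheme in $\Tot(\sE)$ of a section of a vector bundle of rank $2^n+2^{n+1}+|\be|$. Now $\Tot(\sE)$ is smooth over $T$, and its relative dimension exceeds this rank by $n$. Since $W_0$ is smooth of dimension $n$, the Jacobian criterion shows that $\sW\to T$ is smooth along $W_0$. By properness we may shrink $T$ so that $\sW\to T$ is smooth, of relative dimension $n$.

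\smallskip
\emph{Step 5: the other fibres.} Let $t\in T$, $t\neq0$. Over $Z^\circ$, the equations \eqref{e1} and \eqref{e2} say that $\sigma_i=0$ for $i\not\equiv\epsilon$, that
\begin{equation}\label{solve}
y_i=t^{-1}\sigma_i,\qquad y_{i+1}=t^{-2}\delta\sigma_i\qquad(i\equiv\epsilon),
\end{equation}
and that $y_0=0$ if $\epsilon=1$. This eliminates all the fibre coordinates.

For $i\equiv\epsilon$, applying $t^{-p}\delta^{(p)}$ to the $i$-th equation \eqref{e3} gives the $(i+1)$-st. If $\epsilon=1$ the $0$-th equation reads $0=0$. So we are left with
\begin{equation}\label{CI}
\begin{cases}
t^{-p}\sigma_i^{(p)}=\delta^{(p)}\bigl(g_{i-1}+t^{-1}M_{i-1}\sigma_i\bigr)+t^p\bigl(g_i+t^{-2}M_i\delta\sigma_i\bigr)&(i\equiv\epsilon),\\
\sigma_i=0&(i\not\equiv\epsilon),\\
\tau=0,
\end{cases}
\end{equation}
where $g_i$ and $M_i$ are zero for $i=-1$ and $i=n+1$. These are forms of multidegree $\bu^\epsilon(p,a)+\be$.

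They have no common zero in $Z\setminus Z^\circ$, since such a zero would yield a point of $W_t$ by \eqref{solve}. Hence $\Phi_t$ is an isomorphism of $W_t$ onto the subscheme of $Z$ defined by \eqref{CI}. This has dimension $n$, so it is a complete intersection. It is connected, and therefore $W_0$ is connected too. This proves (A) for $m=1$.

\smallskip
For general $m$ take one set of data $P^i,\sigma_i,y_i,g_i,M_i$ for each $a_j$. Let $B$ be the zero locus of $\tau$ and of all the $\sigma_i$, and impose \eqref{e1}--\eqref{e3} on the $j$-th set with parity $\epsilon_j$. The special fibre is the fibre product over $B$ of $m$ coverings \eqref{W0}. It is independent of the $\epsilon_j$, and it is smooth by Lemma \ref{smooth}. Steps 4 and 5 apply with $\sE$ replaced by the direct sum of the $m$ corresponding bundles. So (A) is proved.

\smallskip
We pass to (B1). The numbers $H^n$ and $\ch_k(T)\cdot H^{n-k}$ are constant in a smooth polarized family with connected base. By \eqref{chern}, deformation equivalence over $\ZZ$ implies numerical equivalence.

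Conversely, take the chain of Lemma \ref{path}. Apply (A) to two consecutive terms, with $m=1$ and with $Z$ a projective space over $\overline\FF_p$. We get two families, defined over a finite field and polarized by $\Phi^*\hol(1)$, with the same special fibre. So consecutive terms are deformation equivalent over $\ZZ$, and (B1) follows.

For (B2), note that adding a common multidegree neither creates nor destroys numerical equivalence. Choose $D\geq(n+1)^4$ at least as large as all entries of $\bd$ and $\bd'$, let $\be$ be $D$-abundant, and apply (B1).

For (B3), add entries $1$ until $\bd$ and $\bd'$ have the same length. By hypothesis we can then write
\[
\bd'-\bd=\sum_{a\geq1}\mu_a\bigl([pa]-[a]\bigr),\qquad\mu_a\in\ZZ.
\]
Equality of the degrees gives $\sum\mu_a=0$. Equality of the $s_k$ gives $(p^k-1)\sum\mu_aa^k=0$ for $1\leq k\leq n$. Hence the polynomial $\sum\mu_az^a$ is divisible by $z(1-z)^{n+1}$ in $\ZZ[z]$. By \eqref{rho} this means that $\bd'-\bd$ is an integral combination of the $\rho(p,a)$. So $\bd'-\bd=\bu'-\bu$, where
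\[
\bu=\sum_{j=1}^m\bu^{\epsilon_j}(p,a_j),\qquad\bu'=\sum_{j=1}^m\bu^{1-\epsilon_j}(p,a_j)
\]
for suitable $a_j,\epsilon_j$. With $\be=\bu$ we have $\bd+\be=\bd+\bu$ and $\bd'+\be=\bd+\bu'$. We conclude by (A), with $\bd$ as the additional multidegree.
\qed

\section{Applications}

Let $\sM$ be the stack of smooth connected polarized projective $n$-folds. It is algebraic and locally of finite type over $\ZZ$ \cite[Chapter ``Quot and Hilbert spaces'']{St}.

Sernesi's theorem holds over $\ZZ$, so the phenomena above are not due to extra small deformations in characteristic $p$. We recall the standard argument. In this section entries $1$ are omitted.

\begin{lemma}\label{open}
The morphism $U_\bd\to\sM$ is smooth. Its image $\sM_\bd$ is open, irreducible and smooth over $\ZZ$. For $\bd\neq\bd'$ the images are disjoint.
\end{lemma}

\begin{proof}
Let $R'\to R$ be a surjection of local Artin rings. Let $(X',L')$ be a smooth polarized family over $R'$ whose restriction to $R$ is a complete intersection $V(f_1,\dots,f_c)\subset\PP^{n+c}_R$. As $n\geq2$, the groups $H^1(\hol(j))$ of the closed fibre vanish. So the modules $H^0(X',L'^{\otimes j})$ are free and commute with base change.

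Lift the coordinates. By Nakayama's lemma they embed $X'$, and the forms of degree $j$ surject onto $H^0(X',L'^{\otimes j})$. Hence each $f_i$ lifts to a form $f_i'$ vanishing on $X'$. The inclusion $X'\subset V(f_1',\dots,f_c')$ is an equality on the closed fibre, and $X'$ is flat, so it is an equality. Thus $U_\bd\to\sM$ is smooth, which gives the second assertion.

Finally, the Hilbert series of $X(\bd)$ is
\[
(1-z)^{-n-1}\prod_i(1+z+\dots+z^{d_i-1}),
\]
and this determines $\bd$.
\end{proof}

\subsection{The moduli space near a common limit}

\begin{corollary}\label{local}
For every prime $p$ and every $m\geq1$ there is a smooth polarized $n$-fold $(W_0,L)$ over $\overline\FF_p$ which is a limit of complete intersections of $2^m$ different multidegrees. At least $2^m$ irreducible components of $\sM_{\overline\FF_p}$ pass through it.

Moreover $H^1(W_0,L^{\otimes j})\neq0$ for some $j$. In particular $W_0$ is not an iterated univariate covering of a complete intersection, in line bundles which are powers of $L$, with $L$ the pull back of $\hol(1)$.
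\end{corollary}

\begin{proof}
Apply (A) in projective space, with distinct $a_1,\dots,a_m$. The largest entry occurring in $\rho(p,a)$ is $p(a+n+1)$. So the $\rho(p,a_j)$ are linearly independent, and the $2^m$ multidegrees are distinct. By Lemma \ref{open} the closures of the corresponding loci are distinct irreducible components.

If all $H^1(W_0,L^{\otimes j})$ vanished, cohomology and base change would give these multidegrees the same Hilbert series, which is false. On the other hand, for an iterated covering as in the statement the direct image of the structure sheaf is a sum of line bundles $\hol(j)$, and then all these groups do vanish.
\end{proof}

\subsection{Good reduction over number fields}

The multidegree of a complete intersection in characteristic zero cannot be recovered from a smooth reduction.

\begin{corollary}\label{reduction}
Let $W_0$ be as in Corollary \ref{local}, and let $\bd$ be any of the $2^m$ multidegrees. Then there are a discrete valuation ring $R$, whose fraction field is a number field, and a smooth projective $R$-scheme with geometric special fibre $W_0$, whose geometric generic fibre is a complete intersection of multidegree $\bd$.
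\end{corollary}

\begin{proof}
Choose a smooth chart $U\to\sM$, of finite type over $\ZZ$, and a closed point $u$ mapping to $(W_0,L)$. The preimage $V$ of $\sM_\bd$ is open and flat over $\ZZ$. The point $u$ lies in its closure, since $U\to\sM$ is open. Let $Y$ be an irreducible component of $\overline V$ through $u$, with its reduced structure. It dominates $\operatorname{Spec}\ZZ$.

Choose $h\neq0$ in $\hol_{Y,u}$ vanishing on $Y\setminus V$, and complete $ph$ to a system of parameters $ph,h_1,\dots,h_r$. The ideal $(h_1,\dots,h_r)$ is contained in a prime of dimension one, and this prime does not contain $ph$. It defines an integral one-dimensional subscheme through $u$ whose generic point lies in $V$ and has characteristic zero. Its function field is a number field. Let $R$ be a local ring of its normalization at a point over $u$, and pull back the family on $U$.
\end{proof}

\subsection{Counting connected components}

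\begin{corollary}\label{count}
Fix $D\geq(n+1)^4$, and let $\pi(D)$ be the number of primes up to $D$. Consider the $\binom{c+D-1}{D-1}$ multidegrees of length at most $c$ with entries in $[2,D]$. Each of them gives its own irreducible component of $\sM$.

As $c\to\infty$, all but $O(c^{D-2})$ of these components lie in a union of $O(c^{\pi(D)+n})$ connected components of $\sM$.
\end{corollary}

\begin{proof}
A multidegree which is not $D$-abundant has one of its $D-1$ multiplicities bounded independently of $c$. So there are $O(c^{D-2})$ of them. For the others, by (B1), the connected component is determined by the $\pi(D)$ exponents in the factorization of $\deg\bd$ and by $s_1(\bd),\dots,s_n(\bd)$. Each of these integers is $O(c)$.
\end{proof}

We do not know whether the abundance hypothesis can be dropped from (B1).

\end{document}
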